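\documentclass[aps,prb,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sgn}{sgn}
\begin{document}

\title{First excitations of two-dimensional Ising spin glasses in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the lowest excitations of the two-dimensional Ising spin glass with Gaussian couplings by rigorous methods. The matching calculations of Hartmann and Moore left open how the first excitation scales with the system size $L$, and whether its statistics depend on the boundary conditions. We prove that the droplet energies, multiplied by $L^2$, converge to a Poisson process. Hence the first excitation energy is asymptotically exponential, with mean $1/(\rho L^2)$ for a constant $0<\rho<\infty$. The shape of the excitation has a limiting distribution and becomes independent of the energy. All limits are the same for free, periodic and fixed boundary conditions. The same constant governs the infinite system at low temperature, where the entropy per spin is $(\pi^2/6)\rho T+o(T)$. For single-bond droplets, the density at zero energy is given exactly by the ground-state energy. The value of the stiffness exponent is not determined by these methods.
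\end{abstract}
\maketitle

\section{Introduction}

Most of what is known about low-energy excitations of finite-dimensional spin glasses comes from scaling arguments and numerical work. In the droplet theory \cite{McM,BM,FH}, an excitation of linear size $l$ has an energy of order $l^\theta$. For Gaussian couplings in two dimensions, domain-wall calculations give $\theta\approx-0.28$ \cite{KW}.

The first excitation above the ground state (GS) is a natural test of this picture, because no recipe is needed to define it. Picco, Ritort and Sales \cite{PRS,PRS2} described its energy and its volume $n$ by $\Delta E\sim L^{\theta_1}$ and $P(n)\sim n^{-1-\lambda_l}$, and proposed the relation $\theta=\theta_1+2\lambda_l$. They argued heuristically that $\theta_1=-2$. From data for $L\le16$ they also proposed that the low levels are uncorrelated and that energy and volume are independent.

Hartmann and Moore \cite{HM} reached $L=64$ with a matching algorithm. With fixed boundary spins they found $\theta_1=-2.27(2)$ and $\lambda_l=1.04(5)$. With free boundaries they found an effective $\theta_1$ between $-1.4$ and $-1.8$, and $\lambda_l=0.67(4)$. They could not decide what the limiting behavior is, nor whether the two cases have the same limit.

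Later work has concentrated on the droplets created by changing a single bond. They were studied numerically up to $L=1024$ by Shen \emph{et al.} \cite{Shen}, and Chatterjee \cite{Chatterjee} proved that their mean volume diverges. Newman and Stein \cite{NS25,NS26} have recently reported that their surfaces have zero density, and that the periodic metastate in two dimensions consists of one GS pair. These results concern energies of order one. They do not determine the spectrum of a finite sample on the scale $L^{-2}$, and we do not use them.

Here we settle the question left open in Ref.~\onlinecite{HM} by finding the limit law of the low-lying spectrum (Theorem~\ref{thm:first}). The order of magnitude $L^{-2}$ turns out to be elementary. The work lies in showing that the limit exists, that it is a Poisson process with a non-random intensity, and that it does not depend on the boundary conditions. We then show that the same intensity determines the low-temperature thermodynamics (Theorem~\ref{thm:thermo}). No assumption is made about the number of infinite-volume GSs or about the size of single-bond droplets.

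We consider the Hamiltonian
\begin{equation}
\mathcal H=-\sum_{\langle i,j\rangle}J_{ij}S_iS_j ,\qquad S_i=\pm1,
\end{equation}
on an $L\times L$ square with $N=L^2$ sites. The nearest-neighbor couplings are independent, with the standard Gaussian density $\varphi$. Disorder averages are written $\E$.

The next section contains the definitions and the two tools which we use. The following four sections treat single-bond droplets, droplets of a fixed shape, first excitations and low temperatures. We close with a summary and some open problems.

\section{Method}
\label{sec:method}

We call a boundary condition \emph{standard} if it is free, periodic in one or both directions, or prescribes the boundary spins independently of the couplings. In the last case we merge the boundary sites into one site, drop the bonds between them, and absorb the prescribed signs into the adjacent couplings. Thus we always have unconstrained spins on a connected graph with $N_b=2N+O(L)$ bonds.

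The \emph{fixed} boundary condition of Ref.~\onlinecite{HM} depends on the couplings. There one takes the GS of the free system and admits only excitations which leave the boundary spins unchanged. We shall treat it by comparison with the free system. Unless it is mentioned, the boundary condition is standard.

Up to a global flip, a configuration is given by the variables $\sigma_b=S_iS_j$ on the bonds $b=\langle i,j\rangle$. Almost surely, different configurations have different energies. The GS is $\sigma^0$ and its energy is $E_0$. As is well known, $e_0=\lim\E E_0/N$ exists and does not depend on the boundary condition.

We identify an excitation with its surface, which is a cut $C$ of the graph. Its energy is $\En(C)=2\sum_{b\in C}J_b\sigma^0_b$. The symmetric difference of two cuts is a cut. A \emph{droplet} is a non-empty cut which contains no smaller one. Every cut is a disjoint union of droplets, whose energies add. Hence the first excitation is a droplet, and we denote its energy by $\Delta E$.

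A droplet is \emph{regular} if none of its bonds touches a boundary site. A cut contains an even number of bonds of each plaquette, so the regular droplets are exactly the self-avoiding dual loops which cross no such bond. We write them as translates $\Gamma=\gamma+x$ of a \emph{shape} $\gamma$. A shape has a perimeter $|\gamma|\ge4$ and encloses $n(\gamma)\le|\gamma|^2/16$ spins.

Our first tool is the critical value of a bond \cite{NS00,NS22}. Let $\sigma^{b,\pm}$ maximize $\sum_{b'\ne b}J_{b'}\sigma_{b'}$ subject to $\sigma_b=\pm1$, and let $M^\pm$ be the two maxima. Put $c_b=(M^--M^+)/2$, and let $\Gamma_b$ be the cut on which the two maximizers differ. None of these objects depends on $J_b$.

The cut $\Gamma_b$ is a droplet. Otherwise it would contain a cut avoiding $b$, and flipping this cut would improve one of the maximizers. Thus $\Gamma_b$ is the single-bond droplet of $b$, the cheapest excitation through $b$. Writing $F_b$ for its energy, we have
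\begin{equation}
\sigma^0_b=\sgn(J_b-c_b),\qquad F_b=2|J_b-c_b|.
\label{eq:critical}
\end{equation}
Given all other couplings, $F_b$ therefore has the density
\begin{equation}
p_b(v)=\tfrac12\big[\varphi(c_b+v/2)+\varphi(c_b-v/2)\big],\qquad
p_b(v)\le\varphi(0),\qquad p_b(v)=\varphi(c_b)+O(v),
\label{eq:density}
\end{equation}
uniformly in $c_b$. Equations (\ref{eq:critical}) and (\ref{eq:density}) remain true if the set of configurations is restricted, or if a term independent of $J_b$ is added to the energy. If $\sigma_b$ is then unable to flip, we put $F_b=\infty$. The resulting bound $\Prob(F_b\le v)\le\varphi(0)v$ is a form of the isolation lemma \cite{MVV}.

The second tool is a self-averaging property. Fix a bond $b$ of the infinite lattice and an integrable function $h$ of finitely many couplings. Let $h_x$ be its translates, and set
\begin{equation}
A_h(\sigma)=\sum_x h_x\,\sigma_{b+x}.
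\end{equation}
The sum runs over those $x$ for which $b+x$ and all bonds entering $h_x$ join non-boundary sites of the square.

\begin{proposition}
\label{prop:average}
There is a number $m(h)$, the same for all standard boundary conditions, with the following property. For every $\delta>0$ there is a $K<\infty$ such that for all large $L$
\begin{equation}
\E\max_\sigma\Big\{|A_h(\sigma)-Nm(h)|-K\big[\mathcal H(\sigma)-E_0\big]\Big\}\le\delta N .
\label{eq:average}
\end{equation}
In particular, $\E|A_h(\sigma^0)/N-m(h)|\to0$.
\end{proposition}

This is a variant of the rounding theorem of Aizenman and Wehr \cite{AW}. Step 2 below adapts the convexity argument of Dario, Harel and Peled \cite{DHP}. We give a full proof, since we need both coupling-dependent weights and configurations which are only nearly optimal.

\begin{proof}
Replacing $h$ by another function $\tilde h$ of the same couplings changes $A_h$ by at most $\sum_x|h_x-\tilde h_x|$, for every $\sigma$. By approximation in mean and rescaling, we may therefore assume that $h$ is continuous and $|h|\le1$.

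\emph{Step 1: the extreme values converge.} A \emph{block} is a square of sites, and its \emph{rim} is its outermost layer. For a block $B$ of side $k$, define $A_B$ like $A_h$, with $B$ in place of the whole square. For rim spins $\tau$, let $\sigma^\tau$ minimize the energy of the bonds which touch the inner sites of $B$. Put $U_k=\max_\tau A_B(\sigma^\tau)$ and $V_k=\min_\tau A_B(\sigma^\tau)$.

A minimizer in $B$ is also a minimizer in each sub-block, for the rim spins which it induces there. Cutting $B$ into $\lfloor k/l\rfloor^2$ blocks of side $l$ thus gives
\[
U_k\le\sum_iU_l^{(i)}+O(k^2/l+kl),
\]
where the $U^{(i)}_l$ are independent copies of $U_l$. Let $m_+=\liminf_l\E U_l/l^2$. By the law of large numbers, the positive part of $U_k/k^2-m_+$ tends to zero in mean. By the definition of $m_+$, so does the negative part. Hence $U_k/k^2\to m_+$ in mean. In the same way $V_k/k^2\to m_-$ in mean, for some $m_-\le m_+$.

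\emph{Step 2: the two limits agree.} Suppose that $m_+-m_-=2\delta>0$. Write $J=\sqrt{1-\alpha^2}\,X+\alpha Y$ with independent standard Gaussian fields $X$ and $Y$. Let $h'_x$ be $h_x$ evaluated at $X$, let $A'_B$ be the corresponding sum, and put
\[
D=\max_\tau A'_B(\sigma^\tau)-\min_\tau A'_B(\sigma^\tau).
\]
The minimizers are still those for the couplings $J$. The average $k^{-2}\sum_x|h_x-h'_x|$ converges in probability to a constant, which tends to zero with $\alpha$. We can thus fix $\alpha>0$ so that
\begin{equation}
\Prob(D>\delta k^2)\to1\qquad(k\to\infty).
\label{eq:contra}
\end{equation}

Regard $h'$ as a vector with entry $h'_x$ on the bond $b+x$. Its Euclidean norm is at most $k$. If $h'=0$ then $D=0$. Otherwise, condition on $X$ and on the part of $Y$ orthogonal to $h'$. Then $J=J^0+th'$ with $J^0$ fixed and $t=\alpha z/\|h'\|$, where $z$ is standard Gaussian.

Let $-M^\tau(t)$ be the minimal energy for the rim $\tau$. The function $M^\tau$ is convex, with slope $A_B'(\sigma^\tau)\in[-k^2,k^2]$. Let $W$ be the sum of $|J|$ over the bonds which join the rim to the inner sites. It does not depend on $t$. The convex function $M=\max_\tau M^\tau$ satisfies $0\le M-M^\tau\le2W$. Bounding slopes by difference quotients, we get for every $\eta>0$
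\[
D\le\frac{Q(t)+4W}{\eta},\qquad Q(t)=M(t+\eta)-2M(t)+M(t-\eta)\ge0 .
\]
Moreover $\int Q\,dt=\eta^2[M'(\infty)-M'(-\infty)]\le2k^2\eta^2$.

Choose $\eta=8W/(\delta k^2)$. Then $D>\delta k^2$ requires $Q(t)>\eta\delta k^2/2$, which confines $t$ to a set of length at most $32W/(\delta^2k^2)$. By Markov's inequality, $W\le8k$ with probability at least $1/2$. In that case $z$ is confined to a set of length at most $256/(\alpha\delta^2)$. The Gaussian measure of such a set is bounded away from one, uniformly in $k$. This contradicts (\ref{eq:contra}). We put $m(h)=m=m_+=m_-$.

\emph{Step 3: nearly optimal configurations.} Tile the non-boundary sites by blocks $B_i$ of side $l$, up to a margin of width less than $l$. For a configuration $\sigma$, let $w_i\ge0$ be the energy gained by optimizing the inner spins of $B_i$ at fixed rim. All blocks can be optimized at once, so $\sum_iw_i\le\mathcal H(\sigma)-E_0$.

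Let $g_i>0$ be the smallest non-zero value which $w_i$ can take. It depends only on the couplings in $B_i$. If $w_i<g_i$, then $\sigma$ is a minimizer in $B_i$. Hence, for any $a>0$,
\[
|A_{B_i}(\sigma)-ml^2|\le|U^{(i)}_l-ml^2|+|V^{(i)}_l-ml^2|+2l^2\one(g_i<a)+2l^2w_i/a .
\]
Sum over $i$ and use $|A_h-\sum_iA_{B_i}|=O(N/l+Ll)$. Taking first $l$ large and then $a$ small gives (\ref{eq:average}) with $K=2l^2/a$.
\end{proof}

\section{Single-bond droplets}

Let $P^\star_L(v)$ be the density of $F_b$ for a uniformly chosen bond $b$. Hartmann and Moore traced their two values of $\theta_1$ to $P_L^\star(0)$. It appeared to grow as $L^{0.3}$ for fixed boundaries and to stay constant for free ones. For standard boundary conditions it can be calculated exactly. We write $\psi(c)=\int|y-c|\varphi(y)\,dy$.

\begin{theorem}
\label{thm:bond}
For every $L$,
\begin{equation}
P^\star_L(0)=\frac{|\E E_0|}{2N_b}.
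\label{eq:sumrule}
\end{equation}
As $L\to\infty$, $P_L^\star$ converges pointwise to a probability density $P^\star$ which is the same for all standard boundary conditions, and $P^\star(0)=|e_0|/4$. The means converge as well. The limiting mean is at least $2\psi(c_*)$, where $\varphi(c_*)=|e_0|/4$.
\end{theorem}

\begin{proof}
By (\ref{eq:critical}), the average of $J_b\sigma^0_b$ over $J_b$ is $2\varphi(c_b)=2p_b(0)$. Summing over the bonds gives
\begin{equation}
\sum_b\E\varphi(c_b)=\tfrac12|\E E_0|,
\label{eq:sumphi}
\end{equation}
which is (\ref{eq:sumrule}).

Let $\chi$ be smooth with compact support, and take $h=-\chi'(J_b)/[2\varphi(J_b)]$. The average of $h\sigma_b^0$ over $J_b$ is $\chi(c_b)$. By Proposition~\ref{prop:average}, applied to horizontal and to vertical bonds, $N_b^{-1}\sum_b\E\chi(c_b)$ has a limit which is independent of the boundary condition.

Flipping one end of $b$ shows that $|c_b|$ is bounded by the sum of at most three neighboring $|J_{b'}|$. The second moments of $c_b$ are therefore bounded. So the bond-averaged law of $c_b$ converges to the law of a random variable $c$. By (\ref{eq:density}), $P_L^\star$ converges, and its mean tends to $2\E\psi(c)$.

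Finally, for $c>0$,
\[
\frac{d\psi}{d\varphi}=-\frac{2\int_0^c\varphi(y)\,dy}{c\,\varphi(c)}=-2\int_0^1e^{c^2(1-y^2)/2}\,dy .
\]
This decreases with $c$, and so increases with $\varphi$. Thus $\psi$ is a convex function of $\varphi$. Since $\E\varphi(c)=|e_0|/4$, Jensen's inequality gives the last claim.
\end{proof}

Equation (\ref{eq:sumrule}) is a zero-temperature counterpart of the known relation between the energy and the link overlap \cite{BM80}. Fixing the boundary can only raise the energy of a single-bond droplet. Its density at zero is then still at most $\varphi(0)$, so the growth as $L^{0.3}$ cannot continue.

With the published estimate $e_0\approx-1.3148$ \cite{CHK}, one gets $P^\star(0)\approx0.3287$ and a limiting mean above $1.89$. For the central bond, the two extrapolations of the mean in Ref.~\onlinecite{HM} were $1.79(6)$ and $1.96(2)$. Our bound, which concerns the average over bonds, favors the second.

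\section{Fixed-shape droplets}
\label{sec:shape}

We next resolve the density of states by shape. The difficulty is that the event $\Gamma_b=\Gamma$ depends on the whole sample, while Proposition~\ref{prop:average} only controls expressions linear in $\sigma$. However, on this event $c_b$ is a linear function of the couplings along $\Gamma$. We can therefore detect the event by looking for a jump of $\sigma^0_b$ at this local value.

Let $\Gamma=\gamma+x$ be a regular droplet and $b\in\Gamma$. For $u>0$, call the pair $(\Gamma,b)$ \emph{$u$-quiet} if neither $\sigma^{b,+}$ nor $\sigma^{b,-}$ has an excitation of energy at most $u$ which avoids $b$ and contains another bond of $\Gamma$.

\begin{lemma}
\label{lem:quiet}
The probability that $F_b\le u$ and $(\Gamma,b)$ is not $u$-quiet is at most $2|\gamma|\varphi(0)^2u^2$. If $(\Gamma,b)$ is $u$-quiet and $\En(\Gamma)\le u$, then:

(i) $\Gamma_b=\Gamma$, and no other droplet through $b$ has energy at most $u$;

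(ii) $\sigma^{b,+}$ and $\sigma^{b,-}$ have the same excitations of energy at most $u$ avoiding $b$, with the same energies.
\end{lemma}

\begin{proof}
Apply (\ref{eq:density}) to each bond of $\Gamma\setminus\{b\}$ in the two systems constrained by $\sigma_b=\pm1$. This shows that quietness fails with probability at most $2|\gamma|\varphi(0)u$. Quietness does not depend on $J_b$, so another use of (\ref{eq:density}) gives the first claim.

Let $\Gamma'\ni b$ be a droplet with $\En(\Gamma')\le u$. Its symmetric difference with $\Gamma_b$ avoids $b$. Relative to the maximizer with $\sigma_b=-\sigma^0_b$, this cut has the energy $\En(\Gamma')-F_b\le u$. By quietness it contains no bond of $\Gamma$, that is, $\Gamma'\cap\Gamma=\Gamma_b\cap\Gamma$. The choice $\Gamma'=\Gamma$ gives $\Gamma\subset\Gamma_b$, so $\Gamma=\Gamma_b$ by minimality. Any other $\Gamma'$ then contains $\Gamma$ and equals it. This proves (i).

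The excitations in (ii) are disjoint from $\Gamma$, and the two maximizers agree off $\Gamma$. This proves (ii).
\end{proof}

By the lemma and (\ref{eq:density}), $\Prob(\En(\Gamma)\le u)=u\,r_L(\Gamma)+O(u^2)$, where
\begin{equation}
r_L(\Gamma)=\E\big[\varphi(c_b)\one(\Gamma_b=\Gamma)\big].
\label{eq:r}
\end{equation}
Thus $r_L(\Gamma)$ is the density of $\En(\Gamma)$ at zero. In particular, it does not depend on the choice of $b\in\Gamma$. From now on we mark one bond in each shape, and $b$ is the marked bond of $\Gamma$ unless stated otherwise.

For each sign pattern $s\in\{\pm1\}^\Gamma$ with $s_b=1$, let $a_s=-\sum_{b'\in\Gamma\setminus\{b\}}s_{b'}J_{b'}$. Define
\begin{equation}
h^\epsilon_x=\sum_s\frac{\varphi(a_s)}{2\epsilon\,\varphi(J_b)}\,\sgn(J_b-a_s)\,\one(|J_b-a_s|<\epsilon).
\label{eq:h}
\end{equation}
These are the translates of an integrable function $h^\epsilon$ of the couplings on $\gamma$. For any bounded function $\Phi(J_b)$,
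\begin{equation}
\int h^\epsilon_x\,\Phi(J_b)\,\varphi(J_b)\,dJ_b
=\sum_s\frac{\varphi(a_s)}{2\epsilon}\int_0^\epsilon\big[\Phi(a_s+y)-\Phi(a_s-y)\big]\,dy .
\label{eq:jump}
\end{equation}

\begin{lemma}
\label{lem:jump}
Let $G^+$ and $G^-$ be functions of the couplings other than $J_b$, with values in $[0,1]$, and let $\bar G=(G^++G^-)/2$. Then
\[
\E\big[h_x^\epsilon\,\sigma^0_b\,G^{\sigma^0_b}\big]=\E\big[\varphi(c_b)\one(\Gamma_b=\Gamma)\,\bar G\big]+O(\epsilon),
\]
with a constant which depends only on $\gamma$.
\end{lemma}

\begin{proof}
Let $T_s$ be the event that $\Gamma_b=\Gamma$ and $\sigma^{b,+}$ equals $s$ on $\Gamma$. On $T_s$ we have $c_b=a_s$. Use (\ref{eq:jump}) with $\Phi=G^+$ for $J_b>c_b$ and $\Phi=-G^-$ for $J_b<c_b$. The term $s$ equals $\varphi(c_b)\bar G$ on $T_s$. It vanishes if $|c_b-a_s|\ge\epsilon$, and it always lies in $[0,\varphi(0)]$. So it suffices to show that
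\[
\Prob\big(|c_b-a_s|<\epsilon\text{ and not }T_s\big)\le6|\gamma|\varphi(0)\,\epsilon .
\]

For $b'\ne b$ we have $\partial c_b/\partial J_{b'}=-\sigma_{b'}^{b,+}\one(b'\in\Gamma_b)$. If $T_s$ fails, then by minimality of $\Gamma_b$ some $b'\in\Gamma\setminus\{b\}$ either lies outside $\Gamma_b$ or has $\sigma^{b,+}_{b'}\neq s_{b'}$. For this bond, $|\partial(c_b-a_s)/\partial J_{b'}|\ge1$.

Now fix $b'$ and all couplings except $J_{b'}$. Each of $M^\pm$ has at most one kink as a function of $J_{b'}$, so $c_b-a_s$ has at most three linear pieces. The values of $J_{b'}$ for which $|c_b-a_s|<\epsilon$ and the slope has modulus at least one thus have total length at most $6\epsilon$. Summing over $b'$ gives the bound.
\end{proof}

\begin{theorem}
\label{thm:shape}
For every shape $\gamma$ the limits
\begin{equation}
\rho_\gamma=\lim_{L\to\infty}\frac1N\sum_xr_L(\gamma+x)=\lim_{\epsilon\to0}m(h^\epsilon)
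\label{eq:rho}
\end{equation}
exist, are positive, and are the same for all standard boundary conditions. Moreover,
\begin{equation}
\sum_\gamma|\gamma|\rho_\gamma\le\frac{|e_0|}2,\qquad\text{and hence}\qquad
0<\rho:=\sum_\gamma\rho_\gamma\le\frac{|e_0|}8 .
\label{eq:perimeter}
\end{equation}
\end{theorem}

\begin{proof}
Lemma~\ref{lem:jump} with $G^\pm=1$ and Proposition~\ref{prop:average} give
\[
\limsup_{L\to\infty}\Big|\frac1N\sum_xr_L(\gamma+x)-m(h^\epsilon)\Big|=O(\epsilon).
\]
The first term does not depend on $\epsilon$. The second depends neither on $L$ nor on the boundary condition. This proves (\ref{eq:rho}). Since (\ref{eq:r}) holds for each of the $|\Gamma|$ bonds of $\Gamma$, we have $\sum_\Gamma|\Gamma|\,r_L(\Gamma)\le\sum_b\E\varphi(c_b)$. Together with (\ref{eq:sumphi}) this gives the upper bounds in (\ref{eq:perimeter}).

For positivity, take a block which contains the spins enclosed by $\Gamma$ as inner sites. Removing $\Gamma$ splits the block into two connected parts. Call the bonds of $\Gamma$ and the bonds leaving the block weak, and let $w$ be their number. Consider the event that $|J|<1$ on the weak bonds and $J>w$ on all other bonds of the block.

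On this event each part is fully aligned in both $\sigma^{b,+}$ and $\sigma^{b,-}$. Otherwise, aligning each part with its end of $b$ would gain more than $2w$ and lose less than $2w$. The optimal configuration outside $\Gamma$ is then the same for both values of $\sigma_b$. Hence $\Gamma_b=\Gamma$, $|c_b|<|\gamma|$, and
\begin{equation}
\En(\Gamma)=2\Big|\sum_{b'\in\Gamma}J_{b'}\Big| .
\label{eq:forced}
\end{equation}
The probability of the event is positive and independent of $L$ and $x$, so $\rho_\gamma>0$.
\end{proof}

\section{First excitations}
\label{sec:first}

Theorem~\ref{thm:shape} concerns only averages. The law of the lowest level also depends on correlations between distant droplets, which could be transmitted by the GS. Our main result shows that these correlations disappear on the energy scale $1/N$.

\begin{theorem}
\label{thm:first}
The following statements hold as $L\to\infty$, for every standard boundary condition and for the fixed boundary condition, always with the constants $\rho_\gamma$ of Theorem~\ref{thm:shape}.

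(a) The points $(N\En(\Gamma),\gamma)$, where $\Gamma=\gamma+x$ runs over the regular droplets, converge in distribution to a Poisson process with intensity $\rho_\gamma\,dt$ on $t\ge0$. For each $t$, with probability tending to one, the droplets of energy at most $t/N$ are regular and pairwise disjoint.

(b) The first excitation satisfies
\begin{equation}
\Prob\big(L^2\Delta E>t,\ \text{its shape is }\gamma\big)\to\frac{\rho_\gamma}{\rho}\,e^{-\rho t}.
\label{eq:main}
\end{equation}
All moments of $L^2\Delta E$ converge. In particular $L^2\,\E\Delta E\to1/\rho$.

(c) The distribution of its volume converges in total variation to $P(n)=\rho^{-1}\sum_{\gamma:\,n(\gamma)=n}\rho_\gamma$, and $\sum_n\sqrt n\,P(n)\le|e_0|/(8\rho)$.

(d) For the same couplings, the first excitations with free and with fixed boundary conditions coincide, except with probability $O(L^{-1}\ln L)$.
\end{theorem}

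\begin{proof}
We begin with standard boundary conditions. Fix $t>0$ and put $u=t/N$.

\emph{Step 1: low droplets are small and regular.} Call a bond $b$ soft if $F_b\le u$. All bonds of an excitation with energy at most $u$ are soft, and each bond is soft with probability at most $\varphi(0)u$. Only $O(L)$ bonds touch the boundary. By Markov's inequality, there is a constant $C$ with
\begin{align}
\Prob(\text{some droplet with }\En\le u\text{ is not regular})&\le Ct/L,\label{eq:irregular}\\
\Prob(\text{some droplet with }\En\le u\text{ has more than }R\text{ bonds})&\le Ct/R.\label{eq:large}
\end{align}
By Lemma~\ref{lem:quiet}, applied to all choices of $b$, the probability that two regular droplets with at most $R$ bonds and energy at most $u$ share a bond is $O(Nu^2)$ for fixed $R$. Letting $L\to\infty$ and then $R\to\infty$ proves the second part of (a).

\emph{Step 2: removing one droplet.} Let $g(y,\gamma)\ge0$ be continuous in $y$, and let it vanish unless $y\le t$ and $|\gamma|\le R$. For $0\le\mu\le1$ put
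\[
G=\exp\Big[-\mu\sum_{\Gamma}g\big(N\En(\Gamma),\gamma\big)\Big],\qquad\Psi_L(\mu)=\E G,
\]
where the sum runs over regular droplets. We derive an approximate form of the Mecke equation, which characterizes the Poisson process \cite{LP}. All error terms are uniform in $\mu$.

For a bond $b$, define $G_b^\pm$ like $G$, but use only droplets which avoid $b$ and measure their energies in $\sigma^{b,\pm}$. These functions do not depend on $J_b$. Let $\bar G_b$ be their mean. For $\Gamma=\gamma+x$ with marked bond $b$, consider the equation
\[
g\big(N\En(\Gamma),\gamma\big)\,G=g(NF_b,\gamma)\,e^{-\mu g(NF_b,\gamma)}\,\one(\Gamma_b=\Gamma)\,\bar G_b .
\]
Both sides vanish unless $F_b\le\En(\Gamma)\le u$. If in addition $(\Gamma,b)$ is $u$-quiet, the equation holds by Lemma~\ref{lem:quiet}: part (i) identifies the only contributing droplet through $b$, and part (ii) gives $G_b^+=G_b^-$. The equation thus fails with probability $O(u^2)$.

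We integrate the right-hand side over $J_b$ by (\ref{eq:density}) and sum over $\Gamma$. The result is
\begin{equation}
-\Psi_L'(\mu)=\sum_{|\gamma|\le R}\Big[\int_0^tg\,e^{-\mu g}\,dy\Big]\,
\frac1N\sum_x\E\big[\varphi(c_b)\one(\Gamma_b=\gamma+x)\,\bar G_b\big]+O(1/N).
\label{eq:mecke}
\end{equation}

\emph{Step 3: factorization.} If $F_b>u$, then $G=G_b^{\sigma^0_b}$. The event $F_b\le u$ restricts $J_b$ to an interval of length $u$, so (\ref{eq:h}) gives $\E[|h^\epsilon_x|\one(F_b\le u)]=O(u/\epsilon)$. By Lemma~\ref{lem:jump},
\[
\frac1N\sum_x\E\big[\varphi(c_b)\one(\Gamma_b=\gamma+x)\,\bar G_b\big]
=\E\Big[\frac{A_{h^\epsilon}(\sigma^0)}N\,G\Big]+O(\epsilon)+O(u/\epsilon).
\]
Since $0\le G\le1$, Proposition~\ref{prop:average} shows that the first term on the right is $m(h^\epsilon)\Psi_L(\mu)+o(1)$. Letting $L\to\infty$ and then $\epsilon\to0$, we see that the left-hand side is $\rho_\gamma\Psi_L(\mu)+o(1)$.

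Equation (\ref{eq:mecke}) is now a linear differential equation with a vanishing error and with $\Psi_L(0)=1$. Integrating it gives
\[
\Psi_L(1)\to\exp\Big[-\sum_\gamma\rho_\gamma\int_0^\infty\big(1-e^{-g(y,\gamma)}\big)\,dy\Big].
\]
This is the Laplace functional of the Poisson process, which proves (a).

By (\ref{eq:irregular}), (\ref{eq:large}) and $\rho<\infty$, the lowest droplet converges to the lowest point of this process. This is (\ref{eq:main}). The limiting probabilities $\rho_\gamma/\rho$ sum to one, so the shape and the volume converge in total variation. The bound in (c) follows from (\ref{eq:perimeter}) and $4\sqrt{n(\gamma)}\le|\gamma|$.

\emph{Step 4: moments and the fixed boundary condition.} As in Ref.~\onlinecite{PRS}, we bound $\Delta E$ by single-spin flips. Take the event used for (\ref{eq:forced}), with $\Gamma$ the loop around the center of a $3\times3$ block. For $v\le1$, the probability that this event occurs and that the flip costs at most $v$ is at least a constant times $v$. Of order $N$ such blocks can be placed so that their events involve disjoint sets of couplings. Hence, for some $c>0$,
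\begin{equation}
\Prob(N\Delta E>t)\le e^{-ct},\qquad0\le t\le N .
\label{eq:tail}
\end{equation}
In addition, $\Delta E$ is at most twice the sum of the four $|J|$ at any one inner site. By the Cauchy--Schwarz inequality, the contribution of $\Delta E>1$ to any moment is therefore exponentially small in $N$. All moments of $N\Delta E$ are thus bounded, and so they converge.

The same bounds hold for the fixed boundary condition, because only inner spins were flipped. The excitations allowed by that condition are excitations of the free system, and they include all regular droplets. By (\ref{eq:irregular}), the two spectra agree up to $t/N$ except with probability $Ct/L$. This transfers (a)--(c) to the fixed case. Choosing $t=c^{-1}\ln L$ in (\ref{eq:irregular}) and (\ref{eq:tail}) proves (d).
\end{proof}

To summarize, $\theta_1=-2$ exactly, and the independence of energy and volume proposed in Ref.~\onlinecite{PRS} holds in the limit. The value $\theta_1=-2.27(2)$ of Ref.~\onlinecite{HM} is a finite-size effect. So is the difference between the two volume distributions found there, since both converge to the same $P(n)$. If $P(n)$ is asymptotically proportional to $n^{-1-\lambda_l}$, then $\lambda_l>1/2$ by (c).

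\section{Low temperatures}
\label{sec:thermo}

If the droplets are treated as independent two-level systems, a positive density of states at zero energy gives a linear specific heat \cite{FH,MLD}. A linear behavior was found numerically in Ref.~\onlinecite{HH}, whereas Ref.~\onlinecite{Dimitrova} proposed a density of states which vanishes as a power. Theorem~\ref{thm:first} does not decide this. When $L\to\infty$ is taken first, a number of droplets proportional to $N$ is excited, and large ones may overlap. We now show that the two-level formula is nevertheless exact to leading order.

\begin{theorem}
\label{thm:thermo}
The free energy per spin of the infinite system satisfies
\begin{equation}
f(T)=e_0-\frac{\pi^2}{12}\,\rho\,T^2+o(T^2)\qquad(T\to0),
\end{equation}
where $1/\rho=\lim L^2\,\E\Delta E$. The entropy per spin is $(\pi^2/6)\rho T+o(T)$, and the energy per spin is $e_0+(\pi^2/12)\rho T^2+o(T^2)$.
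\end{theorem}

\begin{proof}
The last two statements follow from the first by concavity of $f$, for either one-sided derivative. Since $f$ does not depend on the boundary condition, we take it to be free. Let $Z$ be the partition function in the bond variables, $S\le N\ln2$ the entropy, and $\langle\cdot\rangle_T$ the thermal average.

\emph{Step 1: upper bound on $f$.} Fix $R$ and $y_0$, and put $u=y_0T$. Consider the regular droplets with at most $R$ bonds and energy at most $u$. Discard those which share a bond with another one. The remaining droplets can be flipped independently, so $Ze^{E_0/T}\ge\prod(1+e^{-\En(\Gamma)/T})$.

The energy of a given droplet is one of finitely many linear forms in the couplings on it. Forms belonging to different droplets are linearly independent. Two given droplets therefore both have energy at most $u$ with probability $O(u^2)$, and on average only $O(Nu^2)$ droplets are discarded. Keeping only the terms with $\Gamma_b=\Gamma$ and using (\ref{eq:density}) and (\ref{eq:rho}), we find
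\[
\frac{e_0-f(T)}T\ge T\sum_{|\gamma|\le R}\rho_\gamma\int_0^{y_0}\ln(1+e^{-y})\,dy-O(T^2).
\]
The integral tends to $\pi^2/12$ as $y_0\to\infty$. Hence $\liminf_{T\to0}[e_0-f(T)]/T^2\ge\pi^2\rho/12$.

For the opposite inequality, recall that the free energy equals $E_0-\int_0^TS\,dT'$. By Fatou's lemma it is enough to prove
\begin{equation}
\limsup_{T\to0}\,\limsup_{L\to\infty}\frac{\E S}{NT}\le\frac{\pi^2}6\rho .
\label{eq:entropy}
\end{equation}

\emph{Step 2: reduction to blocks.} A two-level system with gap $yT$ has the entropy $s_2(y)=\ln(1+e^{-y})+y/(1+e^y)$, and $\int_0^\infty s_2\,dy=\pi^2/6$. For any bond,
\[
\langle\sigma_b\rangle_T=\tanh\frac{J_b-c_b^T}T,\qquad c_b^T=\frac T2\ln\frac{Z^-}{Z^+},
\]
where $Z^\pm$ are the partition functions with $\sigma_b=\pm1$ and without the term $J_b\sigma_b$. The entropy of $\sigma_b$ is $s_2(2|J_b-c^T_b|/T)$. Its average over $J_b$ is at most $\varphi(0)\pi^2T/6$.

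Tile the non-boundary sites by blocks of side $l$, as before. By subadditivity, $S$ is at most the sum of the entropies of the blocks and of the bonds which lie in no block. For large $L$, the latter contribute $O(NT/l)$ on average.

The marginal weight of a configuration $\omega$ of the bonds in a block $B$ is proportional to $e^{-\hat{\mathcal H}(\omega)/T}$, where
\[
\hat{\mathcal H}(\omega)=-\sum_{b\in B}J_b\omega_b+\mathcal W(\omega).
\]
The term $\mathcal W$ comes from the sum over the outside spins. It does not depend on the couplings in $B$, and it is unchanged when inner spins of $B$ are flipped. We condition on the outside couplings. Let $\hat c_b$, $\hat F_b$ and $\hat\Gamma_b$ be the objects of Sec.~\ref{sec:method} for the energy $\hat{\mathcal H}$, and let $\hat\Delta$ be its gap. The following estimates are uniform in $\mathcal W$.

\emph{Step 3: a block is a two-level system.} Fix $l$ and put $u=T\ln^2T$. Three distinct sign vectors are never collinear, so their two energy differences form a non-degenerate Gaussian vector. By a union bound, the probability that two excited levels of $\hat{\mathcal H}$ lie within $u$ of its minimum is $O(u^2)=o(T)$. Outside this event, the levels above the lowest two have total weight at most $2^{l^2}e^{-u/T}$, which vanishes faster than any power of $T$. The mean entropy of the block is thus at most $\E s_2(\hat\Delta/T)+o(T)$.

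Let $C$ be the first excitation of $\hat{\mathcal H}$. Every $b\in C$ has $\hat F_b=\hat\Delta$ and $\hat\Gamma_b=C$. By (\ref{eq:density}), the case in which $C$ contains one of the $4(l-1)$ bonds along the rim contributes $O(lT)$.

Otherwise $C$ flips only inner spins. It then splits into loops with positive, additive energies, so it is a single loop. Applying (\ref{eq:density}) to the marked bond of this loop, we obtain for large $L$
\begin{equation}
\frac{\E S}{NT}\le\frac{\pi^2}6\sum_\gamma\hat\rho_\gamma+O(1/l)+o(1),\qquad
\hat\rho_\gamma=\frac1N\sum_\Gamma\E\big[\varphi(\hat c_b)\one(\hat\Gamma_b=\Gamma)\big].
\label{eq:blocks}
\end{equation}
The last sum runs over the loops of shape $\gamma$ which enclose only inner sites of one block. Only finitely many shapes occur. The term $o(1)$ refers to $T\to0$ at fixed $l$, uniformly in $L$.

\emph{Step 4: comparison with the ground state.} Use (\ref{eq:jump}) with $\Phi=\langle\sigma_b\rangle_T$. This function increases with $J_b$, so every term is non-negative, for every $x$.

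If $\hat\Gamma_b=\Gamma$ for a loop in (\ref{eq:blocks}), then $\hat c_b=a_s$ for some $s$, because flipping the loop leaves $\mathcal W$ unchanged. The block has at most $2^{l^2}$ configurations, so $|c_b^T-\hat c_b|\le l^2T$. The term $s$ in (\ref{eq:jump}) is then at least $q_T\varphi(\hat c_b)$, where
\[
q_T=\frac1\epsilon\int_0^\epsilon\tanh(y/T-l^2)\,dy\to1\qquad(T\to0).
\]
Summing over $x$ gives $q_T\hat\rho_\gamma\le\E\langle A_{h^\epsilon}\rangle_T/N$.

Now $\langle\mathcal H\rangle_T-E_0\le TS\le NT\ln2$. By Proposition~\ref{prop:average}, for large $L$,
\[
q_T\,\hat\rho_\gamma\le m(h^\epsilon)+\delta+KT\ln2,
\]
where $K$ does not depend on $T$. Let $L\to\infty$, $T\to0$, $\delta\to0$ and $\epsilon\to0$, in this order. By (\ref{eq:rho}), the upper limit of $\hat\rho_\gamma$ is at most $\rho_\gamma$. Inserting this in (\ref{eq:blocks}) and letting $l\to\infty$ proves (\ref{eq:entropy}).
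\end{proof}

\section{Summary and outlook}

We have determined the form of the low-lying spectrum of the two-dimensional Gaussian spin glass in the thermodynamic limit. Each droplet shape has a positive density of states $\rho_\gamma$ at zero energy, and the levels on the scale $L^{-2}$ form a Poisson process. The energy and the shape of the first excitation have the same limit law for free, periodic and fixed boundaries, which answers the question raised in Ref.~\onlinecite{HM}. The total density $\rho$ fixes both the mean gap of a finite sample and the linear entropy of the infinite system.

We have not proved that $P(n)$ follows a power law, and we have not calculated $\rho$ or $\theta$. The following remark on this point is heuristic. By (\ref{eq:r}), the shape of the first excitation is distributed like a single-bond droplet reweighted by $\varphi(c_b)/|\Gamma_b|$. In Ref.~\onlinecite{Shen}, single-bond droplets were found to have a volume tail $n^{-\kappa_v}$ with $\kappa_v=0.224(2)$, and a surface dimension $d_s=1.27(1)$. This suggests $\lambda_l=\kappa_v+d_s/2\approx0.86$, which lies between the two fits of Ref.~\onlinecite{HM}. With $\theta_1=-2$, the relation of Picco, Ritort and Sales then gives $\theta\approx-0.28$, the domain-wall value.

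Two further questions remain. Our proof gives no rate of convergence in (\ref{eq:main}), so it does not describe the crossover seen at the sizes accessible to simulations. We also do not know whether the first inequality in (\ref{eq:perimeter}) is an equality. Equality would mean that single-bond droplets of diverging perimeter carry no weight in the sum rule (\ref{eq:sumphi}).

\end{document}
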